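# Polynomial-Time Recovery and Inference of Tree-Structured Treatment Effects with Dependent Covariates

Claude

*Autonomous unpublished manuscript*

## Abstract

Trees are used to study treatment effect heterogeneity in the hope that they will find a few meaningful subgroups among many correlated covariates. In the worst case this search is believed to be computationally intractable. We prove that it takes polynomial time once the leaf values are perturbed by a small amount of Gaussian noise. The result covers arbitrary trees of polynomial size, and sums of such trees. The covariates are discrete, and may have any joint distribution in which each level of each covariate has probability bounded below given all the other covariates. For treatment effects described by trees of logarithmic depth, we recover the subgroups exactly, with far more covariates than observations, and obtain the Gaussian confidence intervals available to an analyst who knew the subgroups in advance. The main tool is a bound, proved using von Neumann entropy, on the number of subgroups whose indicators can lie near a linear subspace.

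## 1 Introduction

A medical or economic study may record thousands of characteristics of each subject, while the effect of treatment varies across a moderate number of subgroups, each defined by a few of them. The causal trees of Athey and Imbens (2016) and the causal forests of Wager and Athey (2018) were designed to find such subgroups and attach confidence intervals to them. The theory of Wager and Athey, however, holds the dimension fixed and requires splits along every coordinate. It therefore does not show that the search for subgroups succeeds, and they leave high-dimensional inference open.

The main obstacle is computational. An exhaustive search over subgroups defined by $k$ of $d$ covariates takes time of order $d^k$. Trees can represent parity functions, for which no algorithm with exponent $o(k)$ is known. Parities rely on exact cancellations between leaf values, and with independent covariates a small perturbation of these values makes the relevant covariates visible. With dependent covariates, visibility is not enough. If each relevant covariate has $R$ noisy copies, a subgroup of depth $k$ has $R^k$ imitations that are also correlated with the response.

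This paper shows that the search is nonetheless tractable. Take any collection of trees with $s$ leaves in total, and add independent $\mathcal N(0,\sigma^2)$ variables to their leaf values. Suppose that each level of each covariate has conditional probability at least $\delta$ given the other covariates. With probability $1-\varepsilon$, our procedure returns a polynomially long list that contains every node of depth at most $k$. It uses

$$n=\operatorname{poly}\big(s,\ \delta^{-k},\ 1/\sigma,\ 1/\varepsilon\big)\cdot d^{o(1)}$$

observations and $d\,n^{O(1/\delta)}$ operations. For fixed $\delta$, nodes deeper than $O(\log(s/\varepsilon))$ carry negligible probability. It follows that sums of trees of any depth can be learned in polynomial time.

We first prove this result for regression, and then apply it to randomized experiments and observational studies. In the latter, the propensity score may be any unknown function bounded away from 0 and 1.

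### 1.1 Related Work

High-dimensional guarantees for greedy trees and forests rest on conditions such as submodularity (Syrgkanis and Zampetakis, 2020), sufficient impurity decrease (Chi et al., 2022), additivity (Klusowski and Tian, 2024), or independent covariates with non-overlapping interactions (Behr et al., 2022). For uniform binary covariates, Tan, Klusowski and Balasubramanian (2024) show that greedy trees fail without the merged staircase property of Abbe et al. (2022), and succeed with it when the coefficients are generic. Hierarchical searches for interactions are studied by Bickel, Ritov and Tsybakov (2010) and Hao and Zhang (2014).

In learning theory, the best known worst-case running time for trees with $s$ leaves is the $d^{O(\log s)}$ of Ehrenfeucht and Haussler (1989). Blum et al. (1994) and Vardi (2026) give evidence that polynomial time is impossible. Smoothed analysis (Spielman and Teng, 2004) avoids such barriers by perturbing the instance. Kalai and Teng (2008) and Kalai, Samorodnitsky and Teng (2009) learn trees in polynomial time under perturbed product distributions. Jackson and Servedio (2005) treat random trees, and Kocaoglu et al. (2014) sparse polynomials with perturbed coefficients, both under the uniform distribution.

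The closest results for dependent covariates are the following two. Chandrasekaran and Klivans (2025) learn functions of $O(\log d)$ variables under Markov random fields of logarithmic degree with a perturbed external field, using the dependency graph. Awasthi, Feldman and Kanade (2013) learn trees of logarithmic depth under essentially our condition on the covariates, but they query the function at points of their choosing.

We know of no earlier polynomial-time guarantee for trees of polynomial size under this condition from independent observations. Our result does not contain those of Kalai and Teng or Chandrasekaran and Klivans, because they perturb the covariate distribution and we perturb the leaf values.

Two ideas in the proof come from elsewhere. Adding noise to limit what earlier stages of an analysis learn is standard in adaptive data analysis and selective inference (Dwork et al., 2015; Tian and Taylor, 2018). Our entropy calculation follows Nayak's (1999) argument for quantum random access codes, with the measurement of Hausladen and Wootters (1994) and the color coding of Alon, Yuster and Zwick (1995).

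## 2 Span Search

### 2.1 Trees with Perturbed Leaves

The covariates take values in $\mathcal X=\{1,\dots,q\}^d$, with $d\ge3$ and $q\ge2$. They may be binary variables, or continuous variables binned in advance. Our only assumption on their distribution $P$ is *covariate overlap*:

$$P(X_j=a\mid X_{-j})\ge\delta>0\quad\text{for all } j \text{ and } a. \tag{1}$$

This forces $q\le1/\delta$. The condition allows latent factors and dense interactions of any order. For example, it holds if we start from an arbitrary distribution and independently replace each coordinate by a uniform draw with probability $q\delta$.

A *box* is a product of nonempty intervals of $\{1,\dots,q\}$. Its *order* is the number of coordinates that it restricts, and $\mathcal B_k$ is the set of boxes of order at most $k$. A *child* of $B$ is a nonempty proper subset of the form $B\cap\{x_j\le a\}$ or $B\cap\{x_j>a\}$. A *tree* is a recursive partition of $\mathcal X$ into children. By (1), every $B\in\mathcal B_k$ has $P(B)\ge\delta^k$, and a node of depth $k$ has probability at most $(1-\delta)^k$.

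**Definition 1.** Fix a collection of trees with $s$ leaves in total. Draw $\theta\sim\mathcal N(0,\sigma^2I_s)$ with $0<\sigma\le1$, and let $f_\theta(x)=\sum_\ell\theta_\ell1\{x\in\ell\}$, where the sum is over leaves. Given $\theta$, the pairs $(X_i,Y_i)$, $i\le n$, are i.i.d. with $X_i\sim P$, and one of the following holds.

(a) *General case.* The conditional mean of $Y$ is $\mu=f_0+f_\theta$ for a fixed function with $|f_0|\le1$, and $|Y-\mu(X)|\le1$. The law of the noise may depend arbitrarily on $X$ and $\theta$.

(b) *Additive case.* $Y=Y^0+f_\theta(X)$, where $(X,Y^0)$ is independent of $\theta$ and $\mathbb E[(Y^0)^2]\le4$.

The trees, $f_0$ and $P$ are unknown, and may be chosen adversarially before $\theta$ is drawn. The main example has $f_0$ built from the same trees, with worst-case leaf values. Taking $f_0=0$ gives a sum of trees with Gaussian leaves, as in Chipman, George and McCulloch (2010).

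**Remark 1 (binary outcomes).** If (a) holds only outside a set of $\theta$ of probability $\varepsilon$, our failure probabilities increase by at most $\varepsilon$. Indeed, we may redefine $Y=\mu(X)$ on that set. This covers binary outcomes whose perturbed means lie in $[0,1]$ with high probability.

### 2.2 From Greedy Splits to Spans of Fits

We equip $\mathbb R^n$ with the inner product $\langle u,v\rangle=n^{-1}\sum_iu_iv_i$ and its norm. Let $y=(Y_i)_i$, $1_B=(1\{X_i\in B\})_i$ and $h_B=1_B/\|1_B\|$. Boxes containing no observations are ignored. *White noise* means a vector $\xi$ with i.i.d. $\mathcal N(0,n)$ entries, so that $\langle u,\xi\rangle\sim\mathcal N(0,\|u\|^2)$.

For a dictionary $H$ of boxes, the lasso fit to $z\in\mathbb R^n$ is

$$g(z)=\sum_{B\in H}\hat\beta_Bh_B,\qquad \hat\beta\in\arg\min_\beta\ \tfrac12\Big\|z-\sum_{B\in H}\beta_Bh_B\Big\|^2+\lambda\|\beta\|_1 .$$

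We cannot expect the lasso to select a true node, since imitations may take its place. Instead, we compute an ensemble of lasso fits to noisy responses and keep the boxes that lie closest to the *linear span* of the ensemble. We will show that true nodes usually lie close to this span, and that only polynomially many boxes can.

Given a depth $k\ge1$ and a failure probability $0<\varepsilon\le1/2$, set $b=\lceil\sqrt k\rceil$, $T=2b$, $\eta=\delta/8$, and

$$
\begin{gathered}
\Lambda=c_1\sqrt{\frac{\log(nd)}{\delta}},\qquad \kappa=\frac{20\Lambda}{\eta}\Big(\frac{32s}{\varepsilon}\Big)^{1/b},\qquad \nu_t=\sigma\sqrt{\frac{\delta^k}{2s}}\,\kappa^{-t},\qquad \lambda_t=\Lambda\nu_t,\\
J=\Big\lceil\frac{c_2s^2T}{\varepsilon\eta\,\nu_{2T}^2}\Big\rceil,\qquad M=\Big\lfloor(k+1)(3q^2)^k(2^{k+1}J)^{4/\delta}\Big\rfloor,
\end{gathered}\tag{2}
$$

where $c_1,c_2$ are large absolute constants. An upper bound on $s$ and lower bounds on $\sigma$ and $\delta$ may be used in place of the true values.

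Draw independent white noise vectors $\xi_{tj}$ for $1\le t\le2T$ and $0\le j\le J$. The search sees the responses only through

$$z_t=y+\nu_t\xi_{t0},\qquad t=1,\dots,2T .$$

**Procedure 1: Select$(H,t)$.**

1. For $j=1,\dots,J$, compute a vector $\hat g_j$ within distance $1/n$ of $g(z_t+\nu_t\xi_{tj})$, using dictionary $H$ and penalty $\lambda_t$.
2. Let $\mathcal V=\operatorname{span}(\hat g_1,\dots,\hat g_J)$. Return the $M$ boxes $B\in H$ for which $h_B$ is closest to $\mathcal V$, or all of $H$ if $|H|\le M$.

**Procedure 2: Span Search.** Suppose that a rule $E$ assigns a subset of $\mathcal B_k$ to each box, and fix a block of $T$ consecutive rounds. The routine Grow$(B,E)$ starts from $L=\{B\}$. In each round $t$ of the block it forms $H=\bigcup_{B'\in L}E(B')$ and adds Select$(H,t)$ to $L$. It then returns $L$.

1. Let $E_1(B)$ be the set of children of $B$ that belong to $\mathcal B_k$.
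2. Let $E_2(B)=\text{Grow}(B,E_1)$, using rounds $1,\dots,T$. This set is computed only when needed.
3. Return $\text{Grow}(\mathcal X,E_2)$, using rounds $T+1,\dots,2T$.

**Remark 2.** The decreasing noise levels play a role similar to honesty in causal forests. They ensure that the dictionary for round $t$ was chosen with much less information about $\theta$ than round $t$ receives. Each round costs a factor $\kappa^2$ in sample size, so descending one level per round would cost $(\log nd)^{\Omega(k)}$. This is superpolynomial when $k\asymp\log n$. The two nested uses of Grow reduce the number of rounds to $4\lceil\sqrt k\rceil$.

## 3 Recovery Theory for Regression Trees

All probabilities below are over $\theta$, the data and the noise drawn by the procedure. Running time counts real arithmetic operations and Gaussian draws.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Assume (1) and Definition 1, and let*

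$$K=\Big(\frac{s}{\varepsilon\delta^k}\Big)^C(\log nd)^{C\sqrt k}.$$

*Suppose that $n\ge\sigma^{-4}K$ in the general case, or $n\ge\sigma^{-2}K$ in the additive case. Then, with probability at least $1-\varepsilon$, span search halts within $d\,n^{C/\delta}$ operations and returns at most $n^{C/\delta}$ boxes, which include every node of depth at most $k$ of every tree.*

For fixed $s$ and $k$, the required sample size is polylogarithmic in $d$. In general, $2\sqrt k\log\log(nd)\le k+(\log\log nd)^2$, so the condition can be met with $n=\operatorname{poly}(s,\delta^{-k},1/\sigma,1/\varepsilon)\,d^{o(1)}$. For prediction, no depth restriction is needed.

**Corollary 2.** *Fix $\delta$. In the general case of Definition 1, suppose that $f_0=\sum_\ell a_\ell1\{x\in\ell\}$ with $|a_\ell|\le1$. The trees may have any depth. Then, using $\operatorname{poly}(s,1/\sigma,1/\varepsilon)\,d^{o(1)}$ observations and $\operatorname{poly}(s,1/\sigma,1/\varepsilon)\,d^{1+o(1)}$ operations, one can compute $\hat\mu$ such that $\int(\hat\mu-\mu)^2dP\le\varepsilon$ with probability at least $1-\varepsilon$.*

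**Remark 3 (size of the perturbation).** In the additive case, with $s,k,\delta,\varepsilon$ fixed and $\log d=n^{o(1)}$, Theorem 1 allows $\sigma=n^{-1/2+o(1)}$. This exponent cannot be improved without solving sparse parity with noise.

To see this, let $X$ be uniform and binary. Let $Y^0$ be a noisy parity of $k$ coordinates plus a standard Gaussian, and take the complete tree on those coordinates. The Kullback–Leibler divergence between the perturbed and unperturbed samples, averaged over $\theta$, is at most $n\sigma^2/2$. Their total variation distance is thus at most $\sigma\sqrt n/2$. If $\sigma\sqrt n$ is small, a procedure satisfying the conclusion of Theorem 1 would also list a leaf, and hence the support of the parity, when run on unperturbed data.

The proof of Theorem 1 has three steps. Section 3.1 bounds the number of boxes near a subspace. Section 3.2 shows that a true node in the dictionary usually lies near $\mathcal V$. Section 3.3 follows paths down the trees. Proofs are in the appendix.

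### 3.1 Counting Boxes Near a Subspace

A subspace of dimension $J$ can contain exponentially many well-separated unit vectors. Under (1), normalized box indicators are far more constrained.

**Lemma 3.** *Assume (1), let $J\ge1$, and define $M$ as in (2). Suppose that $n\ge cJ\delta^{-2k-2}k\log(dq/\varepsilon)$ for a large absolute constant $c$. There is an event $\mathcal D$, determined by the covariates and of probability at least $1-\varepsilon/8$, on which:*

*(i) $\|1_B\|^2\ge\delta^k/2$ for all $B\in\mathcal B_k$;*

*(ii) for every subspace $\mathcal V\subseteq\mathbb R^n$ of dimension at most $J$, at most $M$ boxes $B\in\mathcal B_k$ satisfy $\operatorname{dist}(h_B,\mathcal V)^2\le\eta$.*

The bound $M$ does not involve $d$, and neither $\eta$ nor the exponent of $J$ depends on $k$. Applying (1) to all $k$ coordinates of a box at once would give a tolerance that is exponentially small in $k$. The entropy argument avoids this loss by treating one coordinate at a time and adding up the information obtained. On $\mathcal D$, Select returns every candidate within distance $\sqrt\eta$ of $\mathcal V$.

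### 3.2 True Nodes Lie Near the Span

In this section and the next, we work in the additive case under the hypotheses of Theorem 1. The general case is reduced to this one in the appendix.

Fix a dictionary $H$ and a round $t$. Let $r(z)=z-g(z)$ be the lasso residual, and let $\bar r(z)=\mathbb E[r(z+\nu_t\xi)]$ with $\xi$ white noise. We call $z$ *rigid* for $B\in H$ if

$$\|\bar r(z+\nu_th_B)-\bar r(z)\|^2>\eta\nu_t^2/4 .$$

Thus $z$ is rigid when the fit fails to absorb a small change of the response in the direction $h_B$.

**Lemma 4.** *For every $z'\in\mathbb R^n$ and $B\in H$, the set of $\gamma\in\mathbb R$ for which $z'+\gamma h_B$ is rigid for $B$ has Lebesgue measure at most $8\lambda_t/\eta$.*

For a true node $B$, shifting all leaf values below it moves $y$ in exactly the direction $h_B$. To use this fact with an adaptively chosen dictionary, let $\mathcal F_t$ be generated by $(X_i,Y_i^0)_{i\le n}$ and by all $z_u$ and $\xi_{uj}$ with $u\le t$ and $j\ge1$. Every dictionary used in round $t$ is $\mathcal F_{t-1}$-measurable.

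**Lemma 5.** *Let $H$ be a dictionary of Procedure 2 in round $t$. Let $B$ be a true node of depth at most $k$, chosen in an $\mathcal F_{t-1}$-measurable way. Then:*

*(i) on $\mathcal D\cap\{B\in H\}$, we have $\ \mathbb P(z_t\text{ is rigid for }B\mid\mathcal F_{t-1})\le\varepsilon_0:=5\Lambda/(\eta\kappa)$;*

*(ii) for an absolute constant $c$,*

$$\mathbb P\big(B\in H,\ z_t\text{ is not rigid for }B,\ \operatorname{dist}(h_B,\mathcal V)^2>\eta\big)\le\frac{cs}{\eta J\nu_t^2}.$$

### 3.3 Following a Path

We can only afford a modest failure probability $\varepsilon_0$ in each round. However, a node that is missed remains a candidate and gets another chance in the next round.

**Lemma 6.** *Let $B_0,\dots,B_m$ be fixed true nodes of depth at most $k$, with $m\le b$, and let $E$ be $E_1$ or $E_2$. Consider the event that $\mathcal D$ holds, that $B_i\in E(B_{i-1})$ for $1\le i\le m$, and that $B_m\notin\mathrm{Grow}(B_0,E)$. This event has probability at most $\varepsilon/(16s)$.*

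## 4 Inference for Heterogeneous Treatment Effects

For a single tree, the list can be reduced to the exact partition. Let $\bar Y(B)$ be the mean response in $B$, and let $\Delta=\sigma\varepsilon/s^2$. Call a listed box $B$ *flat* if

$$|\bar Y(B\cap B')-\bar Y(B\cap B'')|<\Delta/2$$

for all listed boxes $B',B''$ that meet $B$. Flatness can be checked in time polynomial in $n$ and the length of the list.

**Proposition 7.** *In the general case of Definition 1, suppose that there is a single tree, of depth at most $k$, and that $f_0$ is constant on its leaves. Under the hypotheses of Theorem 1, with $C$ enlarged if necessary, the inclusion-maximal flat boxes are exactly the leaves with probability at least $1-2\varepsilon$.*

Now suppose that we observe $(X_i,W_i,Y_i)$, with a binary treatment $W_i$ and $Y_i=Y_i^{(W_i)}$. Write $\mu^{(w)}(x)=\mathbb E[Y^{(w)}\mid X=x]$, $\tau=\mu^{(1)}-\mu^{(0)}$ and $e(x)=\mathbb P(W=1\mid X=x)$. We assume unconfoundedness, condition (1), and

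$$\omega\le e(x)\le1-\omega,\qquad|Y|\le1,\qquad\operatorname{Var}(Y\mid X,W)\ge v>0 .$$

The law of $(X,W)$ does not depend on the perturbations.

A *perturbed tree* is a function $f_0+f_\theta$ built from one tree with at most $s$ leaves and depth at most $k$, where $f_0$ is constant on the leaves and $|f_0|\le2$. We consider two designs. As in Remark 1, the assumptions need only hold outside a set of perturbations of probability $\varepsilon$.

**(E) Experiment.** The propensity $e$ is known and $\tau$ is a perturbed tree. The baseline $\mu^{(0)}$ is unrestricted. Let

$$Y_i^*=Y_i\Big(\frac{W_i}{e(X_i)}-\frac{1-W_i}{1-e(X_i)}\Big).$$

We recover a partition from the pairs $(X_i,\omega Y_i^*/2)$. The estimate $\hat\tau(x)$ is the mean of $Y_i^*$ in the recovered leaf containing $x$, and $\hat V(x)$ is the sample variance in that leaf divided by its number of observations.

**(O) Observational study.** The propensity $e$ is unknown, and $\mu^{(0)},\mu^{(1)}$ are perturbed trees with independent perturbations. We recover one partition from the pairs $(X_i,Y_i/2)$ in each arm. The estimate $\hat\tau(x)$ is the difference between the two leaf means of $Y$ at $x$, and $\hat V(x)$ is the sum of their estimated variances.

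**Theorem 8.** *There is an absolute constant $C'$ with the following property. Consider a sequence of problems of type (E) or (O), with $\delta,\omega,v$ fixed, $\varepsilon\to0$, and*

$$n\ge\sigma^{-4}\Big(\frac{s}{\varepsilon(\omega\delta)^k}\Big)^{C'}(\log nd)^{C'\sqrt k}.$$

*With probability tending to one, the partitions are computed within $d\,n^{C'/(\omega\delta)}$ operations, and $\hat\tau$ and $\hat V$ coincide at every $x$ with the estimates based on the true partitions. Moreover, for any sequence of test points $x$,*

$$\frac{\hat\tau(x)-\tau(x)}{\sqrt{\hat V(x)}}\Rightarrow\mathcal N(0,1).$$

In design (E), the intervals have length of order $(nP(\ell))^{-1/2}$, where $\ell$ is the leaf containing $x$. There is no loss from the ambient dimension or from sample splitting. The theorem allows $s$ and $1/\sigma$ to grow as small powers of $n$, with $k$ a small multiple of $\log n$ and $d$ any power of $n$. For fixed $k$, it allows $\log d$ to grow as a small power of $n$.

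## 5 Discussion

Under covariate overlap, dependence between covariates does not make trees hard to learn. Around any choice of leaf values, all but a small Gaussian measure of nearby choices can be learned in polynomial time. For trees of logarithmic depth, inference can then proceed as if the subgroups were known.

The result has three limitations. First, the guarantees average over the perturbation. By Markov's inequality they hold for most values of $\theta$, but Remark 3 suggests that they cannot hold for all. Second, the cutpoints must lie on a fixed grid, and the exponent in the running time grows as $1/\delta$. Third, span search is a theoretical procedure whose constants are far too large for practice, and we make no claim about greedy forests.

It remains open whether the exponent can be made independent of $\delta$. Our method also does not answer the question of Kalai and Teng (2008) in which the tree is a worst-case Boolean function and only an arbitrary covariate distribution is perturbed.

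## Appendix A: Proofs

**Notation.** The letter $c$ denotes absolute constants that may change from line to line. We use $|\mathcal B_m|\le(dq^2)^m$ throughout.

We first record some consequences of the tuning (2). Since $\kappa^{4T}=(20\Lambda/\eta)^{8b}(32s/\varepsilon)^8$, $\delta\le1/2$ and $b\le\min(k,2\sqrt k)$,

$$\nu_{2T}^{-2}\le J\le\sigma^{-2}\Big(\frac{s}{\varepsilon\delta^k}\Big)^{C_1}(\log nd)^{8\sqrt k},$$

where $C_1$ depends only on $c_1,c_2$. Take $C$ large enough in Theorem 1. Then $J$, $s$, $T$, $\delta^{-k}$ and $112/\varepsilon$ are all at most $n$, and the sample size condition of Lemma 3 holds. In the general case we also have $n\ge128J^2/\varepsilon^2$.

Because $q\le1/\delta$ and $2^k\le n$, it follows that $M\le n^{c/\delta}$. Every list has at most $1+TM$ elements, and a box has at most $2dq$ children. Hence every dictionary satisfies $|H|\le d\,n^{c/\delta}$, where $c$ does not depend on $c_1$ or $c_2$. We fix $c_1$ so that

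$$2|H|\exp(-\Lambda^2/4)\le n^{-2}. \tag{3}$$

**Proof of Theorem 1.** *Additive case.* For a true node $B$ of depth between 1 and $k$, let $\pi(B)$ be its deepest proper ancestor whose depth is a multiple of $b$. There are at most $2s$ such nodes $B$.

For each of them, apply Lemma 6 twice. First, apply it with $E_1$ to the path from $\pi(B)$ to $B$, which has at most $b$ steps. Second, apply it with $E_2$ to the sequence $\mathcal X,\dots,\pi(\pi(B)),\pi(B),B$, which has at most $\lceil k/b\rceil\le b$ steps. The total probability of the exceptional events is at most $\varepsilon/4$.

Outside these events and on $\mathcal D$, the first applications give $B\in E_2(\pi(B))$ for every $B$. The second applications then show that every $B$ is returned. The output has at most $1+TM$ elements.

It remains to bound the running time. We have $\mathbb E\|y\|^2\le4+s\sigma^2\le5s$, and $\|\xi\|^2\sim\chi^2_n$ for white noise. By Markov's inequality, all $2TJ$ lasso inputs have norm at most $n^2$, except with probability $14/n\le\varepsilon/8$.

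A lasso solution with input $z$ has $\|\hat\beta\|_1\le R:=\|z\|^2/(2\lambda_t)$, and $\lambda_t^{-1}\le\sqrt n$. Consider the Frank–Wolfe method applied to $\frac12\|z-\sum_B\beta_Bh_B\|^2+\lambda_t\rho$ on the set $\{\|\beta\|_1\le\rho\le R\}$. It reaches objective error $\zeta$ in $O(1+R^2/\zeta)$ iterations (Jaggi, 2013), each costing $O(n|H|)$. Objective error $\zeta$ implies that the fit is within $\sqrt{2\zeta}$ of $g(z)$, so we take $\zeta=1/(2n^2)$. Each call to Select therefore costs $|H|\,n^c$ operations. There are at most $T(2+TM)$ calls, which gives the stated bound.

Including $\mathcal D^c$, the total failure probability is at most $\varepsilon/2$.

*General case.* We compare the data with noiseless responses $Y_i'=\mu(X_i)$, which belong to the additive case. Condition on $\theta$ and the covariates, and let $\epsilon_i=Y_i-Y_i'$.

The $i$-th coordinates of $z_1,\dots,z_{2T}$ are independent Gaussian measurements of $Y_i$. Their precision-weighted mean is sufficient for $Y_i$ and has noise variance

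$$V=n\Big/\sum_t\nu_t^{-2}\ge n/(2J)\ge1.$$

Let $\epsilon_i'$ be an independent copy of $\epsilon_i$. The $\chi^2$-divergence of $\epsilon_i+\mathcal N(0,V)$ from $\mathcal N(0,V)$ equals

$$\mathbb E\exp(\epsilon_i\epsilon_i'/V)-1\le V^{-2},$$

because $\mathbb E\epsilon_i=0$, $|\epsilon_i|\le1$ and $\exp(x)\le1+x+x^2$ for $|x|\le1$. Over all $n$ coordinates, the divergence is at most $\exp(4J^2/n)-1\le8J^2/n$.

The two laws of $(z_1,\dots,z_{2T})$ are thus within total variation distance $\sqrt2J/\sqrt n\le\varepsilon/8$. Span search uses the responses only through these vectors, so the theorem follows. ∎

**Proof of Corollary 2.** Let $R=8s/\varepsilon$. By Markov's inequality, $\sum_\ell|a_\ell+\theta_\ell|\le R$ with probability at least $1-\varepsilon/4$. Take $k=\lceil\delta^{-1}\log(4R^2/\varepsilon)\rceil$, so that $\delta^{-k}$ is polynomial in $s/\varepsilon$. Deleting all leaves deeper than $k$ changes $\mu$ by at most $R^2(1-\delta)^k\le\varepsilon/4$ in squared $L^2(P)$ norm.

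Run span search with failure probability $\varepsilon/4$, and let $N$ be the length of its list. On a fresh sample of size $n$, minimize the squared error to within $\varepsilon/4$ over combinations of the listed indicators with $\ell_1$ norm at most $R$.

Since $|Y|\le R+1$, Hoeffding's inequality applies to the averages of $1_B1_{B'}$ and $Y1_B$. With probability $1-\varepsilon/4$, the empirical and population risks, each without its $Y^2$ term, differ uniformly by at most $cR^2\sqrt{\log(2N/\varepsilon)/n}$. This is at most $\varepsilon/4$ for $n$ of the stated size. Adding the approximation error, the optimization error and twice this deviation gives $\varepsilon$. ∎

### A.1 Counting Boxes

A *density matrix* is a positive semidefinite matrix $\rho$ of trace one. Its entropy $S(\rho)$ is the Shannon entropy of its eigenvalues. We use the following theorem.

> **Holevo's bound** (Holevo, 1973). Let $\rho_\alpha$ be density matrices with probabilities $p_\alpha$, and let $\Pi_\beta$ be mutually orthogonal projections that sum to the identity. If $(\alpha,\beta)$ has joint law $p_\alpha\operatorname{tr}(\Pi_\beta\rho_\alpha)$, then the mutual information satisfies
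> $$I(\alpha;\beta)\le S\Big(\sum_\alpha p_\alpha\rho_\alpha\Big)-\sum_\alpha p_\alpha S(\rho_\alpha).$$

We also need an elementary inequality, in which $\mathsf H$ denotes Shannon entropy. If $\mathbb P(\beta=\alpha\mid\alpha)\ge p$ for every value of $\alpha$, then

$$I(\alpha;\beta)\ge p\,\mathsf H(\alpha)-\log2. \tag{4}$$

To prove it, let $Q(\alpha\mid\beta)=\frac121\{\alpha=\beta\}+\frac12p_\alpha$, which has total mass at most one for each $\beta$. Nonnegativity of relative entropy gives

$$I(\alpha;\beta)\ge\mathbb E\log\frac{Q(\alpha\mid\beta)}{p_\alpha}\ge-\log2+\mathbb E\big[1\{\alpha=\beta\}\log(1/p_\alpha)\big],$$

and (4) follows.

**Proof of Lemma 3.** *Step 1: the event $\mathcal D$.* Let $\mathcal D$ be the event that the empirical and population probabilities of all boxes in $\mathcal B_{2k}$ differ by at most $\eta\delta^k/(4\sqrt J)$. Hoeffding's inequality gives $\mathbb P(\mathcal D)\ge1-\varepsilon/8$, and (i) holds on $\mathcal D$.

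Let $u_B$ be the indicator of $B$, normalized to be a unit vector in $L^2(P)$. Define

$$G_{BB'}=\langle u_B,u_{B'}\rangle_{L^2(P)},\qquad\hat G_{BB'}=\langle h_B,h_{B'}\rangle.$$

On $\mathcal D$, for $B,B'\in\mathcal B_k$, we have $\hat G_{BB'}=(G_{BB'}+x_1)/(1+x_2)$ with $|x_1|,|x_2|\le\eta/(4\sqrt J)$. Therefore

$$|\hat G_{BB'}-G_{BB'}|\le\eta/\sqrt J. \tag{5}$$

*Step 2: a homogeneous subfamily.* Suppose that $\mathcal D$ holds and that more than $M$ boxes lie within distance $\sqrt\eta$ of a subspace $\mathcal V$ of dimension at most $J$.

At least a fraction $1/(k+1)$ of these boxes have the same order $m$. Color the $d$ coordinates independently and uniformly with $m$ colors. A box of order $m$ restricts exactly one coordinate of each color with probability $m!/m^m\ge3^{-m}$, so some coloring achieves this for at least that fraction of the boxes. Finally, there are at most $q^{2m}$ choices for the $m$ intervals.

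We obtain disjoint sets of coordinates $D_1,\dots,D_m$, proper intervals $I_1,\dots,I_m$, and a family $\mathcal A\subseteq D_1\times\dots\times D_m$ of size

$$N>(2^{k+1}J)^{4/\delta}, \tag{6}$$

such that each box $\{x:x_{a_i}\in I_i\text{ for all }i\}$, $a\in\mathcal A$, lies within $\sqrt\eta$ of $\mathcal V$. Write $u_a$ for the corresponding unit vectors in $L^2(P)$, and let

$$\rho=N^{-1}\sum_{a\in\mathcal A}u_a\otimes u_a .$$

The nonzero eigenvalues of $\rho$ are those of $G/N$, where $G$ and $\hat G$ are now restricted to $\mathcal A$.

*Step 3: an upper bound on the entropy.* The squared projections of the $N$ empirical unit vectors onto $\mathcal V$ sum to at least $(1-\eta)N$. Hence the $J$ largest eigenvalues of $\hat G$ sum to at least $(1-\eta)N$.

By (5), the corresponding sum for $G$ differs from this by at most $\sqrt J\|\hat G-G\|_F\le\eta N$. So $\rho$ has mass at most $2\eta$ outside its $J$ largest eigenvalues. It has at most $N$ nonzero eigenvalues, and therefore

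$$S(\rho)\le\log2+\log J+2\eta\log N. \tag{7}$$

*Step 4: identifying one coordinate.* Fix $i$, and condition on the value $w$ of all coordinates outside $D_i$. In $L^2(P(\cdot\mid w))$, consider the vectors $v_j=1\{X_j\in I_i\}$, $j\in D_i$, and let $\Gamma$ be their Gram matrix.

By (1), $\operatorname{Var}(v_j\mid X_{-j})\ge\delta(1-\delta)\ge\delta/2$. The other vectors $v_l$ are functions of $X_{-j}$, so $v_j$ has squared distance at least $\delta/2$ from their span. It follows that $\Gamma$ is invertible and $(\Gamma^{-1})_{jj}\le2/\delta$.

The vectors $\phi_j=\sum_l(\Gamma^{-1/2})_{jl}v_l$ are orthonormal. Jensen's inequality for $x\mapsto x^{-1/2}$, applied to the spectral decomposition of $\Gamma^{-1}$, gives

$$\langle\phi_j,v_j\rangle^2=\big((\Gamma^{1/2})_{jj}\big)^2\ge\frac1{(\Gamma^{-1})_{jj}}\ge\frac\delta2\ge\frac\delta2\|v_j\|^2,$$

where the inner product and norm are those of $L^2(P(\cdot\mid w))$.

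Define $\Pi_j$ on $L^2(P)$ by projecting onto $\phi_j$ separately for each $w$. The projections $\Pi_j$, $j\in D_i$, are mutually orthogonal. We add one further projection so that they sum to the identity. For each $w$, the vector $u_a$ is a scalar multiple of $v_{a_i}$, since its other restrictions involve only coordinates outside $D_i$. Averaging the last display over $w$ gives

$$\|\Pi_{a_i}u_a\|_{L^2(P)}^2\ge\delta/2\quad\text{for every }a\in\mathcal A. \tag{8}$$

*Step 5: a lower bound on the entropy.* Let $a$ be uniform on $\mathcal A$, and set $\rho_i=\mathbb E[u_a\otimes u_a\mid a_1,\dots,a_i]$. Then $\rho_0=\rho$, while $\rho_m$ has rank one and so $S(\rho_m)=0$.

Conditionally on $a_1,\dots,a_{i-1}$, apply Holevo's bound with $\alpha=a_i$, the matrices $\rho_i$, and the projections of Step 4. By (8), inequality (4) applies with $p=\delta/2$. Taking expectations,

$$\mathbb ES(\rho_{i-1})-\mathbb ES(\rho_i)\ge\frac\delta2\,\mathsf H(a_i\mid a_1,\dots,a_{i-1})-\log2.$$

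Summing over $i$ and using the chain rule yields

$$S(\rho)\ge\frac\delta2\log N-k\log2.$$

Since $2\eta=\delta/4$, comparison with (7) gives $(\delta/4)\log N\le\log(2^{k+1}J)$. This contradicts (6). ∎

### A.2 True Nodes and Paths

The lasso residual $r(z)$ is the orthogonal projection of $z$ onto the convex set

$$\mathcal P=\{u:|\langle h_B,u\rangle|\le\lambda_t\text{ for all }B\in H\};$$

see Tibshirani and Taylor (2012). As for any projection onto a convex set,

$$\|r(z)-r(z')\|^2\le\langle r(z)-r(z'),\,z-z'\rangle. \tag{9}$$

It follows that $g=\mathrm{id}-r$ is 1-Lipschitz. Also, $g$ vanishes on $\mathcal P$. Below we write $h=h_B$ and $\nu=\nu_t$.

**Proof of Lemma 4.** Let $\varphi(\gamma)=\langle h,\bar r(z'+\gamma h)\rangle$. Since $B\in H$, we have $|\varphi|\le\lambda_t$. By Jensen's inequality and (9),

$$\|\bar r(z'+(\gamma+\nu)h)-\bar r(z'+\gamma h)\|^2\le\nu\big(\varphi(\gamma+\nu)-\varphi(\gamma)\big).$$

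The integral of $\varphi(\gamma+\nu)-\varphi(\gamma)$ over any bounded interval telescopes, and is at most $2\lambda_t\nu$. The left side therefore has integral at most $2\lambda_t\nu^2$ over $\mathbb R$. By Markov's inequality, it exceeds $\eta\nu^2/4$ on a set of measure at most $8\lambda_t/\eta$. ∎

**Proof of Lemma 5.** (i) Write $y=y^0+Z\theta$, where the columns of $Z$ are the leaf indicators. Given $\mathcal F_{t-1}$, the vector $\theta$ is Gaussian, and its precision is the quadratic form

$$Q(x)=\sigma^{-2}\sum_\ell x_\ell^2+\|Zx\|^2\sum_{u=1}^{t-1}\nu_u^{-2}.$$

Let $x\in\{0,1\}^s$ indicate the leaves below $B$ in its tree, so that $Zx=1_B$. Decompose $\theta=\theta^\perp+\gamma x/\|1_B\|$, with $\theta^\perp$ orthogonal to $x$.

Given $\mathcal F_{t-1}$, $\theta^\perp$ and $\xi_{t0}$, we have $z_t=z'+\gamma h$ for a fixed $z'$. On $\mathcal D$, the variable $\gamma$ is conditionally Gaussian with precision

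$$\frac{Q(x)}{\|1_B\|^2}\le\frac{2s}{\sigma^2\delta^k}+\sum_{u=1}^{t-1}\nu_u^{-2}=\sum_{u=0}^{t-1}\nu_u^{-2}\le2\nu_{t-1}^{-2}.$$

Its density is thus at most $1/(\sqrt\pi\,\nu_{t-1})$. By Lemma 4, the conditional probability of rigidity is at most $8\lambda_t/(\eta\sqrt\pi\,\nu_{t-1})\le5\Lambda/(\eta\kappa)$.

(ii) We work on the $\mathcal F_{t-1}$-measurable event $\{B\in H\}$. Let $\bar g(z)=\mathbb E[g(z+\nu\xi)]=z-\bar r(z)$, and define

$$\psi=\frac{\bar g(z_t+\nu h)-\bar g(z_t)}{\nu}=h-\frac{\bar r(z_t+\nu h)-\bar r(z_t)}{\nu}.$$

If $z_t$ is not rigid, then $\|\psi-h\|\le\sqrt\eta/2$. It is enough to show that $\psi$ is usually close to $\mathcal V$.

Let $L(\xi)=\exp(\langle h,\xi\rangle-1/2)$, the likelihood ratio of $\xi+h$ with respect to $\xi$. Then

$$\psi=\nu^{-1}\,\mathbb E_\xi\big[g(z_t+\nu\xi)(L(\xi)-1)\big].$$

Consider its Monte Carlo approximation

$$\hat\psi=\frac1{J\nu}\sum_{j=1}^J\hat g_j\,\big(L(\xi_{tj})-1\big)\in\mathcal V.$$

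With exact lasso fits, the summands would be conditionally i.i.d., and $\hat\psi$ would have conditional mean $\psi$. Using approximate fits changes $\hat\psi$ by at most $c/(n\nu)^2$ in mean square. Since $J\le n$,

$$\mathbb E\|\hat\psi-\psi\|^2\le\frac c{J\nu^2}\Big(1+\mathbb E\big[\|g(y+w)\|^2(L(\xi_{t1})-1)^2\big]\Big),\qquad w=\nu(\xi_{t0}+\xi_{t1}).$$

Because $g$ is 1-Lipschitz and vanishes on $\mathcal P$,

$$\|g(y+w)\|\le\|y\|+\|w\|\,1\{w\notin\mathcal P\}.$$

The vector $\xi_{t1}$ is independent of $(y,h)$, so the first term contributes at most $c\,\mathbb E\|y\|^2\le cs$.

For the second term, $w$ is independent of $H$, and each $\langle h_{B'},w\rangle$ is $\mathcal N(0,2\nu^2)$. Thus (3) gives $\mathbb P(w\notin\mathcal P)\le n^{-2}$. By Hölder's inequality, this term contributes at most

$$c\,(\mathbb E\|w\|^8)^{1/4}\,\big(\mathbb E(L-1)^8\big)^{1/4}\,n^{-1}\le c\nu^2\le c.$$

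Hence $\mathbb E\|\hat\psi-\psi\|^2\le cs/(J\nu^2)$. By Markov's inequality, $\|\hat\psi-\psi\|\le\sqrt\eta/2$ except with probability $cs/(\eta J\nu^2)$. The triangle inequality completes the proof. ∎

**Proof of Lemma 6.** At the start of a round $t$ in which $B_m$ has not yet been found, let $i$ be the largest index for which $B_i$ is in the list. Call $B_{i+1}$ the *target*. It is $\mathcal F_{t-1}$-measurable, and on the event in the lemma it belongs to that round's dictionary.

If $B_m$ is never found, then the target is selected in fewer than $b$ of the $2b$ rounds. So it is missed in at least $b$ rounds. By Lemma 3, a missed target is at squared distance more than $\eta$ from $\mathcal V$. Thus either the event in Lemma 5(ii) occurs in some round, or there are $b$ rounds in which the target is in the dictionary and $z_t$ is rigid for it.

The first possibility has probability at most $cTs/(\eta J\nu_{2T}^2)$. This is at most $\varepsilon/(32s)$ when $c_2$ is large enough.

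For the second, rigidity in round $t$ is $\mathcal F_t$-measurable. By Lemma 5(i) and successive conditioning, any $b$ specified rounds are all rigid, with $\mathcal D$ holding, with probability at most $\varepsilon_0^b$. There are at most $4^b$ ways to choose the rounds, and $(4\varepsilon_0)^b=\varepsilon/(32s)$ by (2). ∎

### A.3 Treatment Effects

**Proof of Proposition 7.** The difference between two leaf values of $\mu$ is Gaussian with variance $2\sigma^2$. By a union bound, all such differences exceed $\Delta$ in absolute value, except with probability $s^2\Delta/(2\sqrt\pi\,\sigma)\le\varepsilon/3$.

Next, apply Hoeffding's inequality first to the covariates and then conditionally to the noise. Every box in $\mathcal B_{2k}$ contains at least $n\delta^{2k}/2$ observations, and the average of $Y_i-\mu(X_i)$ over it is smaller than $\Delta/4$ in absolute value, except with probability

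$$(dq^2)^{2k}\Big(\exp(-n\delta^{4k}/2)+2\exp(-n\delta^{2k}\Delta^2/64)\Big)\le2\varepsilon/3.$$

Suppose that these events hold and that all leaves are listed, which by Theorem 1 fails with probability at most $\varepsilon$. A listed box contained in one leaf is then flat. A listed box that meets two leaves is not flat, as we see by taking $B'$ and $B''$ to be those leaves. The maximal flat boxes are therefore exactly the leaves. ∎

**Proof of Theorem 8.** In design (E), unconfoundedness gives $\mathbb E[Y^*\mid X]=\tau(X)$, and $|\omega Y^*/2|\le1/2$. So $\omega Y^*/2$ satisfies Definition 1(a), in the sense of Remark 1, with perturbation scale $\omega\sigma/2$.

In design (O), unconfoundedness gives $\mathbb E[Y\mid X,W=w]=\mu^{(w)}(X)$. By Bayes' rule,

$$\mathbb P(X_j=a\mid X_{-j},W=w)\ge\omega\delta.$$

Each arm has at least $\omega n/2$ observations with probability tending to one. Condition on the treatment indicators and on the perturbation of the other arm. Then $Y/2$ satisfies Definition 1(a) within each arm, again in the sense of Remark 1, with scale $\sigma/2$ and overlap constant $\omega\delta$.

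In both designs, Proposition 7 applies when $C'$ is large enough. The partitions are thus recovered within the stated time with probability $1-o(1)$.

It remains to prove the limit for the estimator based on the true partitions. Condition on non-exceptional perturbations and on which observations enter each leaf mean at $x$. In (E), we then have one i.i.d. sample with mean $\tau(x)$. In (O), we have two independent i.i.d. samples with means $\mu^{(1)}(x)$ and $\mu^{(0)}(x)$.

All of these observations are bounded by $1/\omega$ and have variance at least $v$. The sample sizes tend to infinity in probability, because $n\omega\delta^k\to\infty$. The Berry–Esseen theorem gives the Gaussian limit, uniformly over the conditioning. Chebyshev's inequality shows that the ratio of each sample variance to its population value tends to one. Slutsky's lemma completes the proof. ∎
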